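\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\of}{\mathcal{O}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}

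\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Rationality of the Prym moduli spaces of genus five and six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli spaces $\mR_5$ and $\mR_6$ of \'etale double covers of
curves of genus five and six are rational. In both cases we realize the general
Prym curve by a linear algebra datum which can be recovered from it. This
identifies $\mR_5$ birationally with a quotient of $\Gr(5,10)$ by
$\PGL_2\times\SO_5$, and $\mR_6$ with a quotient of $(\PGL_2)^5$ by the
symmetric group on five letters. As a consequence, the moduli space of
principally polarized abelian fivefolds has a unirational parametrization of
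degree $27$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper deals with the rationality problem for the moduli space $\mR_g$ of
connected \'etale double covers of curves of genus $g$. We refer to
\cite{Farkas, VerraSurvey} for its history, and for its connection with the
moduli of abelian varieties. The space $\mR_g$ is known to be rational for
$g\le 4$. The next two cases are of particular interest, since $\mR_5$ and
$\mR_6$ dominate the moduli spaces $\mA_4$ and $\mA_5$ of principally polarized
abelian varieties of dimension four and five. Both are unirational, and for
$\mR_6$ this has been known since the early eighties. To our knowledge, their
rationality has remained open. We prove that they are both rational.

A parametrization has degree one when the parameters can be read off the object
they produce, and we look for models with this property. In genus six the answer
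is very concrete. The quintic del Pezzo surface carries five rational functions
$x_i$, indexed by $\Z/5$, such that $1-x_i=x_{i-1}x_{i+1}$. Apply a general
M\"obius transformation to each of them, and call $y_i$ the resulting functions.
Then the equation
\begin{equation}\label{eq:curve}
y_1y_2y_3y_4y_5-\sum_{i}y_{i-1}y_iy_{i+1}+\sum_i y_i=2
\end{equation}
defines a curve of genus six, which comes with a distinguished point of order two
in its Jacobian. We show that the general Prym curve of genus six arises in this
way, from five M\"obius transformations which are unique up to the automorphisms
of the surface.

In genus five we use a sixfold with two natural maps, one to $\PP^9$ and one to
$\PP^3$. The first one exhibits its linear sections as canonical curves, and the
second one as Prym-canonical curves. Comparing the two allows us to reconstruct
the linear section from the Prym curve.

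In Section~\ref{sec:results} we review earlier work and state our results.
Section~\ref{sec:prelim} gathers the standard facts that we need. Genus six is
treated in Section~\ref{sec:six}, and genus five in Section~\ref{sec:five}; these
two sections are independent of each other.

\section{Context and results}\label{sec:results}

\subsection{Prym curves}
We work over the complex numbers.

\begin{definition}
A \emph{Prym curve} of genus $g$ is a pair $(C,\eta)$, where $C$ is a smooth
connected projective curve of genus $g$, and $\eta$ is a non-trivial line bundle
on $C$ with $\eta^{2}\cong\of_C$.
\end{definition}

For $g\ge 2$, the coarse moduli space $\mR_g$ of Prym curves is irreducible of
dimension $3g-3$. The \emph{Prym-canonical} bundle $\omega_C\otimes\eta$ has
$h^0=g-1$ and $h^1=0$.

\subsection{Earlier parametrizations}
For the rationality of $\mR_2$ and $\mR_3$ see \cite{Dolgachev}; that of $\mR_4$
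is due to Catanese \cite{Catanese}. The unirationality of $\mR_6$ goes back to
Donagi \cite{Donagi}, Mori--Mukai \cite{MM} and Verra \cite{Verra}. Later on,
Farkas and Verra \cite{FV5} dominated $\mR_6$ by a fifteen-dimensional linear
system of four-nodal conic bundles in $\PP^2\times\PP^2$. This is the closest
predecessor of our model, but it involves the choice of a plane sextic model of
the curve, so it is not birational. The unirationality of $\mR_5$ was proved by
Izadi, Lo Giudice and Sankaran \cite{ILS} by means of six-nodal quartic surfaces,
and that of $\mR_7$ by Farkas and Verra \cite{FV7} by means of Nikulin surfaces.
For large $g$, the space $\mR_g$ is of general type \cite{FL}.

\subsection{Our results}

\begin{thm}\label{thm:main}
The moduli spaces $\mR_5$ and $\mR_6$ are rational.
\end{thm}

We deduce this from two birational descriptions:
\begin{itemize}
\item $\mR_6$ is birational to $(\PGL_2)^5/\fS_5$, where $\fS_5$ acts by group
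automorphisms (Theorem~\ref{thm:six});
\item $\mR_5$ is birational to $\Gr(5,\C^2\otimes\C^5)/(\PGL_2\times\SO_5)$
(Theorem~\ref{thm:five}).
\end{itemize}
These quotients are shown to be rational in Propositions~\ref{prop:ratsix}
and~\ref{prop:ratfive}.

\begin{corollary}\label{cor:A5}
There is a dominant rational map $\PP^{15}\dashrightarrow\mA_5$ of degree $27$.
In particular, the unramified cohomology groups
$H^i_{\mathrm{nr}}(\C(\mA_5)/\C,\Q/\Z)$ are annihilated by $27$ for all $i>0$.
\end{corollary}

\begin{proof}
The Prym map $\mR_6\to\mA_5$ is generically finite of degree $27$ by \cite{DS}.
The second claim follows by restriction and corestriction, since these groups
vanish for a rational variety.
\end{proof}

We do not decide whether $\mA_4$ or $\mA_5$ are rational, and we do not consider
$\mR_g$ for $g\ge 7$.

\subsection{Notation}
Projective spaces and Grassmannians parametrize subspaces. The Lagrangian
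Grassmannian of a symplectic vector space $W$ is $\LG(W)$. We write $X\sim Y$
when $X$ and $Y$ are birational. If a group $G$ acts on an irreducible variety
$X$, then $X/G$ stands for any variety with function field $\C(X)^G$. The action
is \emph{generically free} if a general point has trivial stabilizer.

\section{A few preliminaries}\label{sec:prelim}

\subsection{Quotients}
All the groups in this subsection are reductive, possibly disconnected. We will
recognize quotients thanks to the following criterion, see \cite[\S 2]{PV}.

\begin{lemma}\label{lem:orbits}
Let $G$ act on an irreducible variety $X$, and let
$\varphi\colon X\dashrightarrow Y$ be dominant. Suppose that, on a dense open
subset of $X$, two points have the same image if and only if they lie in the same
orbit. Then $Y\sim X/G$.
\end{lemma}

Our main tool to simplify them is the \emph{no-name lemma}, see \cite{BK} and
\cite[\S 4]{CGR}.

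\begin{lemma}\label{lem:noname}
Let $G$ act generically freely on an irreducible variety $X$, and let $\mE$ be a
$G$-linearized vector bundle of rank $r$ on $X$. Over a dense invariant open
subset, $\mE$ has a basis of invariant sections. Hence the total space of $\mE$
and its Grassmann bundles satisfy
\[
\mE/G\sim X/G\times\A^r,\qquad \Gr(k,\mE)/G\sim X/G\times\Gr(k,r).
\]
\end{lemma}

\subsection{The quintic del Pezzo surface}\label{sub:dp}
Let $S\cong\overline{\mM}_{0,5}$ be the quintic del Pezzo surface. It has five
conic bundle structures $\pi_i\colon S\to\PP^1$, whose fiber classes are distinct
and add up to $-2K_S$. Its automorphism group is $\fS_5$, and acts on these five
fibrations as the full permutation group.

In coordinates, $S$ is the blow up of $\PP^1\times\PP^1$ at $(1,1)$,
$(0,\infty)$ and $(\infty,0)$, and $\pi_i$ is given by the function $x_i$, where
\[
x_1=x,\quad x_2=1-xy,\quad x_3=y,\quad
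x_4=\frac{1-y}{1-xy},\quad x_5=\frac{1-x}{1-xy}.
\]
The singular fibers of $\pi_i$ lie over $0,1,\infty$. With indices in $\Z/5$, we
have
\begin{equation}\label{eq:pentagon}
1-x_i=x_{i-1}x_{i+1}.
\end{equation}

The linear system $|-2K_S|$ has dimension $15$. A smooth member $C$ is connected
of genus six, and $\omega_C=\omega_S^{-1}|_C$. We will use the following
classical description of $\mM_6$, which is the starting point of
Shepherd-Barron's proof of its rationality \cite{SB6}.

\begin{proposition}\label{prop:M6}
The natural map $|-2K_S|/\fS_5\dashrightarrow\mM_6$ is birational.
\end{proposition}

\section{Prym curves of genus six}\label{sec:six}

In this section we obtain Prym curves as Lagrangian degeneracy loci on $S$. The
use of symmetric or Lagrangian presentations to produce self-dual sheaves is
classical, see \cite{Beauville, EPW}. The special feature of our situation is
that the relevant Lagrangian Grassmannian is almost homogeneous under
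$(\SL_2)^5$.

\subsection{A distinguished Lagrangian subspace}
Let
\[
\mL_i=\pi_i^*\,\omega_{\PP^1}(0+1+\infty)\cong\pi_i^*\of(1),
\qquad \mE=\bigoplus_{i\in\Z/5}\mL_i .
\]
The space $W_i=H^0(S,\mL_i)$ has basis $a_i=d\log x_i$ and $b_i=d\log(1-x_i)$.
Let $W=\bigoplus W_i=H^0(S,\mE)$. Automorphisms of $S$ permute the $\pi_i$ and
their singular fibers. So the pull-back of differential forms makes $\mE$ into an
$\fS_5$-linearized bundle, and $W$ into a representation of $\fS_5$.

Consider the sum map from $W$ to the space of rational one-forms on $S$. Its
kernel $\Pi_0$ is $\fS_5$-invariant. Looking at residues, we see that the five
forms $d\log x_i$ are linearly independent over $\C$. Therefore
\eqref{eq:pentagon} shows that $\Pi_0$ has basis
\[
k_i=b_i-a_{i-1}-a_{i+1},\qquad i\in\Z/5 .
\]
We endow $W$ with the symplectic form $\theta=\sum\theta_i$, where $\theta_i$ is
the skew-symmetric form on $W_i$ such that $\theta_i(a_i,b_i)=1$. It is preserved
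by the group $G=\prod\SL(W_i)$.

\begin{lemma}\label{lem:Pi0}
The subspace $\Pi_0$ is Lagrangian, and its stabilizer in $\prod\GL(W_i)$
consists of the scalar automorphisms of $W$. In particular, the orbit
$G\cdot\Pi_0$ is dense in $\LG(W)$.
\end{lemma}

\begin{proof}
Let $(u_i)$ be the basis of $\Pi_0^\vee$ dual to $(k_i)$. The projection
$\Pi_0\to W_i$ is the surjective map $u_i\,b_i-(u_{i-1}+u_{i+1})\,a_i$. Hence
\[
\theta_i|_{\Pi_0}=u_i\wedge u_{i+1}-u_{i-1}\wedge u_i ,
\]
and these five forms add up to zero. (This is the identity underlying the
five-term relation for the dilogarithm.)

Suppose that $g\in\prod\GL(W_i)$ preserves $\Pi_0$. The induced automorphism of
$\Pi_0^\vee$ preserves the image of each $W_i^\vee$, which is the plane
$\langle u_i,\,u_{i-1}+u_{i+1}\rangle$. The sum of two consecutive such planes is
the hyperplane $\langle u_{i-1},u_i,u_{i+1},u_{i+2}\rangle$. So all five
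coordinate hyperplanes are preserved, and the automorphism is diagonal, say with
eigenvalues $\lambda_i$. Since it preserves the planes,
$\lambda_{i-1}=\lambda_{i+1}$ for all $i$, so that all the $\lambda_i$ are equal.
Thus $g$ is a scalar on $\Pi_0$, and it is the same scalar on each quotient
$W_i$.

The last claim follows since $G$ and $\LG(W)$ both have dimension $15$.
\end{proof}

\subsection{Description}
For $\Pi\in\LG(W)$, consider the evaluation morphism
\[
e_\Pi\colon \Pi\otimes\of_S\longrightarrow\mE .
\]
We denote by $C_\Pi$ the zero scheme of its determinant, and by $M_\Pi$ its
cokernel.

\begin{proposition}\label{prop:prymsix}
For a general $\Pi\in\LG(W)$, the curve $C_\Pi$ is a smooth member of $|-2K_S|$,
and $M_\Pi=\omega_{C_\Pi}\otimes\eta_\Pi$ for a Prym curve $(C_\Pi,\eta_\Pi)$.
\end{proposition}

\begin{proof}
We drop the subscripts. The kernel $\Lambda$ of the surjection
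$W\otimes\of_S\to\mE$ is a direct sum of line subbundles of the
$W_i\otimes\of_S$. So it is Lagrangian, and defines a morphism $S\to\LG(W)$. The
kernel of $e$ at a point $s$ is $\Pi\cap\Lambda_s$.

In suitable affine charts of $\LG(W)$, the dimension of the intersection with
$\Pi$ is the corank of a generic symmetric matrix. So it is at least two in
codimension three, and where it equals one the determinant defines a smooth
divisor. By Kleiman's transversality theorem \cite{Kleiman} for the action of
$\Sp(W)$, the morphism $e$ has corank at most one everywhere, and $C$ is a smooth
curve. It belongs to $|-2K_S|$ since $\det\mE=\omega_S^{-2}$. In particular $M$
is a line bundle on $C$, and we have an exact sequence
\begin{equation}\label{eq:res}
0\longrightarrow\Pi\otimes\of_S\longrightarrow\mE\longrightarrow M
\longrightarrow 0 .
\end{equation}

On $C$, the kernel of $e$ is the line bundle $N=\Pi\cap\Lambda$, and its cokernel
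is $M=W/(\Pi+\Lambda)$. Since $\Pi$ and $\Lambda$ are Lagrangian,
$N^\perp=\Pi+\Lambda$, hence $M\cong N^{-1}$. Taking determinants in
\[
0\longrightarrow N\longrightarrow\Pi\otimes\of_C\longrightarrow\mE|_C
\longrightarrow M\longrightarrow 0,
\]
we get $M^2\cong M\otimes N^{-1}\cong\det\mE|_C\cong\omega_C^2$. Finally,
\eqref{eq:res} gives $h^0(M)=5$, so $M$ is not isomorphic to $\omega_C$.
\end{proof}

Conversely, the sheaf $M_\Pi$ almost determines $\Pi$. Let $T=(\C^*)^5$ act on
$\mE$ and $W$ by rescaling the five summands.

\begin{lemma}\label{lem:recsix}
Let $\Pi,\Pi'$ be as in Proposition~\ref{prop:prymsix}. The sheaves $M_\Pi$ and
$M_{\Pi'}$ on $S$ are isomorphic if and only if $\Pi'=t\,\Pi$ for some $t\in T$.
\end{lemma}

\begin{proof}
The condition is clearly sufficient. For the converse, observe that
$H^k(S,\mL_i^{-1})=H^k(\PP^1,\of(-1))=0$ for all $k$. By \eqref{eq:res}, any
morphism from $\mE$ to $M_\Pi$ or $M_{\Pi'}$ therefore lifts uniquely to an
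endomorphism of $\mE$. So an isomorphism $M_\Pi\cong M_{\Pi'}$ lifts to an
automorphism $t$ of $\mE$. The $\mL_i$ are pairwise non-isomorphic and have the
same anticanonical degree, hence $\Hom(\mL_i,\mL_j)=0$ for $i\ne j$, and
$t\in T$. Since $\Pi$ is the kernel of $W\to H^0(M_\Pi)$, and likewise for
$\Pi'$, we conclude that $t\,\Pi=\Pi'$.
\end{proof}

The action of $\fS_5$ on $W$ normalizes $G$. By conjugation, it induces an action
on $\overline G=\prod\PGL(W_i)$.

\begin{thm}\label{thm:six}
Sending $g\in G$ to the Prym curve defined by $g\,\Pi_0$ yields a birational map
\[
\overline G/\fS_5\dashrightarrow\mR_6 .
\]
\end{thm}

\begin{proof}
By Lemma~\ref{lem:Pi0} and Proposition~\ref{prop:prymsix}, we get a family of
Prym curves $(C_g,\eta_g)$ over a dense open subset of $G$, with Prym-canonical
bundles $M_g$. By Lemma~\ref{lem:recsix}, the sheaves $M_g$ and $M_{g'}$ on $S$
are isomorphic if and only if $g'^{-1}tg$ preserves $\Pi_0$ for some $t\in T$.
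Since $T$ is the center of $\prod\GL(W_i)$, Lemma~\ref{lem:Pi0} shows that this
happens exactly when $g$ and $g'$ have the same image in $\overline G$.

In particular, the construction descends to $\overline G$. Moreover the map
$\overline G\dashrightarrow|-2K_S|$, $g\mapsto C_g$, is generically finite,
because a curve has finitely many line bundles of order two. Both varieties have
dimension $15$, so this map is dominant. Therefore
$\overline G\dashrightarrow\mR_6$ is dominant as well.

For $\sigma\in\fS_5$ we have $\sigma g\,\Pi_0=(\sigma g\sigma^{-1})\,\Pi_0$,
hence $\sigma_*M_g\cong M_{\sigma g\sigma^{-1}}$. So our map is constant on
$\fS_5$-orbits. Conversely, shrink $\overline G$ so that the curves $C_g$ have no
non-trivial automorphisms, and lie in an open subset of $|-2K_S|$ on which
isomorphic curves are $\fS_5$-equivalent; this is possible by
Proposition~\ref{prop:M6}. Then an isomorphism
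$(C_g,\eta_g)\cong(C_{g'},\eta_{g'})$ is the restriction of some
$\sigma\in\fS_5$. It follows that $\sigma_*M_g\cong M_{g'}$, and thus
$g'=\sigma g\sigma^{-1}$ in $\overline G$. We conclude by
Lemma~\ref{lem:orbits}.
\end{proof}

\begin{rmk}
For $g=(g_i)\in G$, the quotient $y_i=g_i(b_i)/g_i(a_i)$ is a M\"obius transform
of $x_i$. Use the basis $(g\,k_i)$ of $g\,\Pi_0$, and trivialize $\mL_i$
generically by $g_i(a_i)$. The evaluation morphism is then given by the matrix
\[
\begin{pmatrix}
y_1&-1&0&0&-1\\
-1&y_2&-1&0&0\\
0&-1&y_3&-1&0\\
0&0&-1&y_4&-1\\
-1&0&0&-1&y_5
\end{pmatrix}.
\]
Expanding its determinant gives the equation \eqref{eq:curve}.
\end{rmk}

\subsection{Rationality}

\begin{proposition}\label{prop:ratsix}
The quotient $\overline G/\fS_5$ is rational.
\end{proposition}

\begin{proof}
The map $X\mapsto[\mathrm{id}+X]$ from $\mathfrak{sl}(W_i)$ to $\PGL(W_i)$ is
birational, and compatible with conjugation. So $\overline G$ is equivariantly
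birational to the representation $\mathfrak g=\bigoplus\mathfrak{sl}(W_i)$.

The sum of the squares of the residues at $0,1,\infty$ is a non-degenerate
quadratic form on $W_i$, and $\fS_5$ permutes these five forms. Hence
$\mathfrak t=\bigoplus\mathfrak{so}(W_i)$ is a five-dimensional subrepresentation
of $\mathfrak g$, and therefore a direct summand. It is faithful, since $\fS_5$
permutes the five lines $\mathfrak{so}(W_i)$ faithfully. Let $\C^5$ be the
permutation representation. Three applications of Lemma~\ref{lem:noname} give
\[
\mathfrak g/\fS_5\;\sim\;\mathfrak t/\fS_5\times\A^{10}
\;\sim\;(\mathfrak t\oplus\C^5)/\fS_5\times\A^5
\;\sim\;\C^5/\fS_5\times\A^{10},
\]
and $\C^5/\fS_5\cong\A^5$.
\end{proof}

Together with Theorem~\ref{thm:six}, this proves Theorem~\ref{thm:main} for
$\mR_6$.

\section{Prym curves of genus five}\label{sec:five}

An \'etale double cover of a curve of genus five has genus nine, and Mukai
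\cite{Mukai} described the general curves of genus nine as linear sections of
$\LG(\C^6)$. The model below is what his description suggests in the presence of
an involution with centralizer $\SL_2\times\Sp_4$. Our proofs are direct, and do
not use his theorem.

\subsection{A sixfold with two maps}
Let $V$ be a four-dimensional vector space with a symplectic form, and let
$B\subset\bigwedge^2V$ be the hyperplane that this form defines. The wedge
product induces a non-degenerate symmetric bilinear form $q$ on $B$, and
$\SO(B)=\Sp(V)/\{\pm1\}$. Over $\PP(V)$, consider the subbundles
\[
\mP\subset\mT\subset\textstyle\bigwedge^2V\otimes\of
\]
whose fibers at $l\subset V$ are $l\wedge l^\perp$ and $l\wedge V$. Then
$\mT\cong T_{\PP(V)}(-2)$ and $\det\mP\cong\of(-2)$. Recall that $l\mapsto\mP_l$
identifies $\PP(V)$ with the variety of isotropic planes in $B$, and that the
Pl\"ucker coordinates give an isomorphism $\bigwedge^2B^\vee\cong S^2V^\vee$.

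Let $A$ be a two-dimensional vector space. The locus
\[
\Sigma=\{[\phi]\ :\ \phi^*q=0\}\subset\PP(\Hom(A,B))=\PP^9
\]
is defined by three quadrics. Let $\Sigma^\circ$ be the open subset where $\phi$
is injective. Along $\Sigma^\circ$ the map $\phi\mapsto\phi^*q\in S^2A^\vee$ is a
submersion, so the three quadrics meet transversally. The complement of
$\Sigma^\circ$ is the product of $\PP^1$ with a quadric threefold, and has
dimension four. Sending $\phi$ to its image defines a second map
\[
f\colon\Sigma^\circ\longrightarrow\PP(V),
\]
which is a locally trivial fibration with fiber $\PGL_2$. On $\Sigma^\circ$ we
have a tautological isomorphism
\begin{equation}\label{eq:taut}
A\otimes\of_{\PP^9}(-1)\cong f^*\mP .
\end{equation}

\subsection{Description}
Let $U\subset\Hom(A,B)$ be a general subspace of dimension five. Then $\PP(U)$
avoids $\Sigma\setminus\Sigma^\circ$, and $C_U=\Sigma\cap\PP(U)$ is a smooth
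complete intersection of three quadrics. So it is a canonical curve of genus
five, and $H^0(\omega_{C_U})=U^\vee$. We still denote by $f$ the restriction of
$f$ to $C_U$, and we let
\[
M_U=f^*\of(1),\qquad \eta_U=M_U\otimes\omega_{C_U}^{-1}.
\]

\begin{proposition}\label{prop:prymfive}
For a general $U$, the pair $(C_U,\eta_U)$ is a Prym curve. Moreover
$H^0(M_U)=V^\vee$, and $f(C_U)$ is not contained in a quadric.
\end{proposition}

\begin{proof}
The determinant of \eqref{eq:taut} trivializes the square of
$f^*\of(1)\otimes\of_{\PP^9}(-1)$. So $\eta_U^2$ is trivial, and we get an
\'etale double cover $\widetilde\Sigma\to\Sigma^\circ$. Over a fiber of $f$ it is
the cover $\SL_2\to\PGL_2$, hence $\widetilde\Sigma$ is irreducible. Its image in
$\PP^9$ has dimension six. By Bertini's theorem \cite[Theorem 3.3.1]{Lazarsfeld},
the preimage of a general linear space of codimension five is irreducible. So the
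cover does not split over $C_U$, and $\eta_U$ is non-trivial.

By \eqref{eq:taut}, the quadrics on $\PP(V)$ pull back to the linear combinations
of the ten $2\times2$ minors of $\phi$. The quadrics of $\PP(U)$ containing $C_U$
are spanned by the three equations of $\Sigma$. So the last claim holds if these
thirteen quadrics are linearly independent on $U$, which is an open condition on
$\Gr(5,\Hom(A,B))$. Choose a basis of $A$ and an orthonormal basis of $B$, and
consider the space of maps whose two columns are
\[
(z_1,\dots,z_5)\qquad\text{and}\qquad(\lambda_1z_1,\dots,\lambda_5z_5),
\]
for fixed distinct scalars $\lambda_i$. The thirteen quadrics restrict to
$(\lambda_j-\lambda_i)z_iz_j$ for $i<j$, and $\sum\lambda_i^kz_i^2$ for
$k=0,1,2$. These are independent.

In particular $f(C_U)$ is not contained in a plane. So $V^\vee\to H^0(M_U)$ is
injective, hence bijective since $h^0(M_U)=4$.
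\end{proof}

The next lemma gives an intrinsic meaning to the space $A$.

\begin{lemma}\label{lem:recfive}
For a general $U$, the inclusion
$A\subset H^0(C_U,f^*\mT\otimes\omega_{C_U})$ induced by \eqref{eq:taut} is an
equality.
\end{lemma}

\begin{proof}
By Serre duality, it is enough to check that $H^1(C_U,f^*\mT^\vee)$ has dimension
two. The Euler sequence gives
\[
0\longrightarrow f^*\mT^\vee\longrightarrow V^\vee\otimes M_U
\longrightarrow M_U^2\longrightarrow 0 .
\]
Since $H^1(M_U)=0$, this cohomology group is the cokernel of
$S^2V^\vee\to H^0(M_U^2)$. By Proposition~\ref{prop:prymfive} its dimension is
$12-10=2$.
\end{proof}

\begin{thm}\label{thm:five}
Sending $U$ to $(C_U,\eta_U)$ yields a birational map
\[
\Gr(5,\Hom(A,B))\big/\big(\PGL(A)\times\SO(B)\big)\dashrightarrow\mR_5 .
\]
\end{thm}

\begin{proof}
Subspaces in the same orbit clearly define isomorphic Prym curves. For the
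converse, we show how to recover $U$ from $(C,\eta)=(C_U,\eta_U)$. By
Proposition~\ref{prop:prymfive} we have $V=H^0(\omega_C\otimes\eta)^\vee$, and
$f$ is the Prym-canonical map. Note that the bundle $\mT$ does not depend on the
symplectic form. By Lemma~\ref{lem:recfive}, we thus recover
\[
A=H^0(f^*\mT\otimes\omega_C)\subset
\textstyle\bigwedge^2V\otimes H^0(\omega_C)=\bigwedge^2V\otimes U^\vee .
\]
By the definition of \eqref{eq:taut}, this tensor is the inclusion of $U$ in
$\Hom(A,\bigwedge^2V)$.

Consequently, for $U$ and $U'$ in a dense open subset, an isomorphism
$(C_U,\eta_U)\cong(C_{U'},\eta_{U'})$ induces $\alpha\in\GL(A)$ and
$\gamma\in\GL(V)$ such that
\[
U'=(\textstyle\bigwedge^2\gamma)\circ U\circ\alpha^{-1}.
\]
We may assume that the images of the elements of $U$ span $B$, and likewise for
$U'$. Then $\gamma$ preserves $B$, hence the symplectic form up to a scalar.
After rescaling, $\gamma\in\Sp(V)$, so $U$ and $U'$ lie in the same orbit.

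The Grassmannian has dimension $25$ and the group has dimension $13$. So the
image of our map has dimension at least $12=\dim\mR_5$, and we conclude by
Lemma~\ref{lem:orbits}.
\end{proof}

\subsection{Reduction of the group}
We now apply the two-form trick of Shepherd-Barron \cite{SBplane}, that is, we
take the kernel of a skew-symmetric form in odd dimension. A basis $(e_1,e_2)$ of
$A$ defines a symplectic form
\[
\Omega(\phi,\psi)=q(\phi e_1,\psi e_2)-q(\phi e_2,\psi e_1)
\]
on $\Hom(A,B)$, which is invariant under $\SL(A)\times\SO(B)$. Consider the
variety of pairs
\[
I=\{([v],U)\ :\ v\in U\subset v^\perp\}\subset\PP^9\times\Gr(5,\Hom(A,B)).
\]
Its first projection is a bundle with fiber $\Gr(4,v^\perp/v)$. Its second
projection is birational, since the restriction of $\Omega$ to a general $U$ has
a one-dimensional kernel.

Fix an injective map $v$ whose image $P\subset B$ is a non-degenerate plane, and
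let $R$ be the orthogonal complement of $P$ in $B$. By Witt's theorem, the orbit
of $[v]$ under $\PGL(A)\times\SO(B)$ is dense in $\PP^9$. The stabilizer projects
isomorphically onto the subgroup
\[
H=\{(g,h)\in\OO(P)\times\OO(R)\ :\ \det g\,\det h=1\}
\]
of $\SO(B)$. Identify $A$ with $P$ by means of $v$. Then
$\Hom(A,B)=\End(P)\oplus\Hom(P,R)$ with its natural action of $H$, and $v$ is the
identity of $P$. The hyperplane $v^\perp$ consists of the elements whose first
component is self-adjoint. Hence $v^\perp/v=E\oplus F$, where $E$ is the plane of
traceless self-adjoint endomorphisms of $P$, and $F=\Hom(P,R)$. Restricting $I$
to the dense orbit, we deduce from Theorem~\ref{thm:five} that
\begin{equation}\label{eq:slice}
\mR_5\sim\Gr(4,E\oplus F)/H .
\end{equation}

The central element $z=(-\mathrm{id}_P,\mathrm{id}_R)$ of $H$ acts trivially on
$E$, and by $-1$ on $F$. The quotient $\overline H=H/\langle z\rangle$ acts on
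$\Gr(2,F)$ as the subgroup $\PO(P)\times\SO(R)$ of $\PGL(P)\times\SO(R)$.

\begin{lemma}\label{lem:free}
The action of $\overline H$ on $\Gr(2,F)$ is generically free.
\end{lemma}

\begin{proof}
Let $D\subset F$ be a general plane, and let $\Gamma$ be its stabilizer in
$\PGL(P)\times\SO(R)$. The evaluation $\mu\colon D\otimes P\to R$ is a general
linear map. On $D\otimes P$ we have two quadratic forms: the determinant
$\delta$, which is non-degenerate, and $\mu^*q$, which is a general form of rank
three. The eigenvalues of $\mu^*q$ with respect to $\delta$ are therefore
distinct, and their sum is non-zero.

Suppose that $(g,h)\in\GL(P)\times\SO(R)$ preserves $D$, and acts on it by
$k\in\GL(D)$. Then $\tau=k\otimes g$ satisfies $\mu\circ\tau=h\circ\mu$. So
$\tau$ preserves $\mu^*q$, and it multiplies $\delta$ by $\det k\,\det g$. As the
sum of the eigenvalues is non-zero, this factor equals one. Hence $\tau$
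preserves both forms, and acts by $\pm1$ on each of the four eigenlines. Since
$\tau$ determines $h$ and the class of $g$, the group $\Gamma$ is finite.
Moreover, if $g=\mathrm{id}$, then $k^2=\mathrm{id}$ and $\det k=1$, so
$k=\pm\mathrm{id}$. Then $h=\pm\mathrm{id}$, and in fact $h=\mathrm{id}$ since
$\dim R=3$. Thus $\Gamma$ injects into $\PGL(P)$.

The group $\PGL(P)$ is simple, so none of its non-trivial conjugacy classes is
contained in $\PO(P)$. For a general $\gamma\in\PGL(P)$, the stabilizer
$\gamma\Gamma\gamma^{-1}$ of $\gamma D$ therefore meets $\overline H$ trivially.
The constructible set of points with trivial stabilizer in $\overline H$ is thus
dense.
\end{proof}

\begin{lemma}\label{lem:base}
The action of $H$ on $F\oplus P$ is generically free, and
$(F\oplus P)/H\sim\A^4$.
\end{lemma}

\begin{proof}
For $\phi\in F$, let $\beta$ be the self-adjoint endomorphism of $P$ which
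represents $\phi^*q$. By Witt's theorem, the normal subgroup $\SO(R)$ of $H$ acts
simply transitively on the general fibers of $\phi\mapsto\beta$. So we are
reduced to the action of $H/\SO(R)=\OO(P)$ on the five-dimensional space of pairs
$(\beta,p)$.

For a general pair, $(p,\beta p)$ is a basis of $P$, so the stabilizer is
trivial. By the Cayley--Hamilton theorem, the matrices of $\beta$ and $q$ in this
basis are determined by the four invariants
\[
\tr\beta,\qquad \det\beta,\qquad q(p,p),\qquad q(p,\beta p).
\]
These invariants thus separate the general orbits, which are curves. So they
define a dominant map to $\A^4$, and Lemma~\ref{lem:orbits} applies.
\end{proof}

\subsection{Rationality}

\begin{proposition}\label{prop:ratfive}
The quotient $\Gr(4,E\oplus F)/H$ is rational.
\end{proposition}

\begin{proof}
Let $\mQ$ be the rank four quotient bundle on $\Gr(2,F)$, and let $Y$ be its
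total space. The element $z$ acts by $-1$ on the fibers of $\mQ$. By
Lemma~\ref{lem:free}, the action of $H$ on $Y$ is therefore generically free.

A general four-dimensional subspace of $E\oplus F$ meets $F$ along a plane $D$,
and is then given by the graph of a linear map $E\to F/D$. So $\Gr(4,E\oplus F)$
is equivariantly birational to the total space of $E^\vee\otimes\mQ$. Now $E$ is
a representation of $\overline H$. By Lemmas~\ref{lem:free} and~\ref{lem:noname},
the bundle $E^\vee\otimes\of$ has a basis of invariant sections over a dense open
subset of $\Gr(2,F)$. Over this subset we get an $H$-equivariant isomorphism
$E^\vee\otimes\mQ\cong\mQ\oplus\mQ$. The total space of $\mQ\oplus\mQ$ is an
$H$-linearized vector bundle of rank four over $Y$, hence
\begin{equation}\label{eq:Y}
\Gr(4,E\oplus F)/H\sim Y/H\times\A^4 .
\end{equation}

We compute the right hand side by means of the two projections of the variety
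\[
Z=\Gr(2,F)\times F\times P .
\]
The first one is the map $Z\to Y$ sending $(D,\phi,p)$ to $(D,\phi\bmod D)$. The
space $F$ carries an $H$-invariant non-degenerate quadratic form, and
$F=D\oplus D^\perp$ for a general $D$. So, over a dense invariant open subset of
$Y$, this map is an $H$-linearized vector bundle with fiber $D\oplus P$. By
Lemma~\ref{lem:noname},
\[
Z/H\sim Y/H\times\A^4 .
\]
The second projection $Z\to F\oplus P$ is the Grassmann bundle of planes in the
$H$-linearized bundle $F\otimes\of$. By Lemmas~\ref{lem:base}
and~\ref{lem:noname},
\[
Z/H\sim\A^4\times\Gr(2,6).
\]
Comparing with \eqref{eq:Y} gives the claim.
\end{proof}

In view of \eqref{eq:slice}, the space $\mR_5$ is rational. This completes the
proof of Theorem~\ref{thm:main}.

\begin{thebibliography}{EPW01}

\bibitem[Bea00]{Beauville}
A.~Beauville, \emph{Determinantal hypersurfaces}, Michigan Math. J. \textbf{48}
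(2000), 39--64.

\bibitem[BK86]{BK}
F.~Bogomolov and P.~Katsylo, \emph{Rationality of some quotient varieties},
Math. USSR-Sb. \textbf{54} (1986), 571--576.

\bibitem[Cat83]{Catanese}
F.~Catanese, \emph{On the rationality of certain moduli spaces related to curves
of genus $4$}, in: Algebraic geometry (Ann Arbor, 1981), Lecture Notes in Math.
\textbf{1008}, Springer, 1983, 30--50.

\bibitem[CGR06]{CGR}
V.~Chernousov, P.~Gille and Z.~Reichstein, \emph{Resolving $G$-torsors by abelian
base extensions}, J. Algebra \textbf{296} (2006), 561--581.

\bibitem[Dol08]{Dolgachev}
I.~Dolgachev, \emph{Rationality of $\mR_2$ and $\mR_3$}, Pure Appl. Math. Q.
\textbf{4} (2008), 501--508.

\bibitem[Don84]{Donagi}
R.~Donagi, \emph{The unirationality of $\mA_5$}, Ann. of Math. \textbf{119}
(1984), 269--307.

\bibitem[DS81]{DS}
R.~Donagi and R.~Smith, \emph{The structure of the Prym map}, Acta Math.
\textbf{146} (1981), 25--102.

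\bibitem[EPW01]{EPW}
D.~Eisenbud, S.~Popescu and C.~Walter, \emph{Lagrangian subbundles and
codimension $3$ subcanonical subschemes}, Duke Math. J. \textbf{107} (2001),
427--467.

\bibitem[Far11]{Farkas}
G.~Farkas, \emph{Prym varieties and their moduli}, arXiv:1104.2886.

\bibitem[FL10]{FL}
G.~Farkas and K.~Ludwig, \emph{The Kodaira dimension of the moduli space of Prym
varieties}, J. Eur. Math. Soc. \textbf{12} (2010), 755--795.

\bibitem[FV16a]{FV7}
G.~Farkas and A.~Verra, \emph{Prym varieties and moduli of polarized Nikulin
surfaces}, Adv. Math. \textbf{290} (2016), 314--328.

\bibitem[FV16b]{FV5}
G.~Farkas and A.~Verra, \emph{The universal abelian variety over $\mA_5$}, Ann.
Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 521--542.

\bibitem[ILS09]{ILS}
E.~Izadi, M.~Lo Giudice and G.~K.~Sankaran, \emph{The moduli space of \'etale
double covers of genus $5$ curves is unirational}, Pacific J. Math. \textbf{239}
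(2009), 39--52.

\bibitem[Kle74]{Kleiman}
S.~Kleiman, \emph{The transversality of a general translate}, Compositio Math.
\textbf{28} (1974), 287--297.

\bibitem[Laz04]{Lazarsfeld}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[MM83]{MM}
S.~Mori and S.~Mukai, \emph{The uniruledness of the moduli space of curves of
genus $11$}, in: Algebraic geometry (Tokyo/Kyoto, 1982), Lecture Notes in Math.
\textbf{1016}, Springer, 1983, 334--353.

\bibitem[Muk10]{Mukai}
S.~Mukai, \emph{Curves and symmetric spaces, II}, Ann. of Math. \textbf{172}
(2010), 1539--1558.

\bibitem[PV94]{PV}
V.~Popov and E.~Vinberg, \emph{Invariant theory}, in: Algebraic geometry IV,
Encyclopaedia Math. Sci. \textbf{55}, Springer, 1994.

\bibitem[SB88]{SBplane}
N.~Shepherd-Barron, \emph{The rationality of some moduli spaces of plane curves},
Compositio Math. \textbf{67} (1988), 51--88.

\bibitem[SB89]{SB6}
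N.~Shepherd-Barron, \emph{Invariant theory for $S_5$ and the rationality of
$M_6$}, Compositio Math. \textbf{70} (1989), 13--25.

\bibitem[Ver84]{Verra}
A.~Verra, \emph{A short proof of the unirationality of $\mA_5$}, Indag. Math.
\textbf{46} (1984), 339--355.

\bibitem[Ver11]{VerraSurvey}
A.~Verra, \emph{Rational parametrizations of moduli spaces of curves},
arXiv:1112.6095.

\end{thebibliography}

\end{document}
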